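\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\renewcommand\L{\mathcal{L}}
\newcommand\N{\mathcal{N}}
\newcommand\PP{\mathcal{P}}
\newcommand\Res{\mathcal{R}}
\newcommand\eps{\varepsilon}
\newcommand\Sine{\mathrm{Sine}_1}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cau}{Cau}

\begin{document}

\title{Spectral and eigenfunction statistics on well-connected quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

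\begin{abstract}
The predicted universality of nodal statistics on quantum graphs accompanies two more basic predictions, the Bohigas--Giannoni--Schmit conjecture for eigenvalues and the random wave conjecture for eigenfunctions. We prove the first for the Neumann Laplacian on every sequence of metric graphs that contain a pseudorandom spanning subgraph of comparable degree. The degree may diverge arbitrarily slowly, nothing is assumed about short cycles, and the remaining edges may be placed at will. The lengths need only be rationally independent and bounded by a multiple of their mean. For the same graphs we show that the vertex values of eigenfunctions are Gaussian up to local amplitudes. Both results follow from an invariance of the Green function under Gaussian perturbations of rank one, which forces its minors to be Cauchy random matrices.
\end{abstract}

\maketitle

\section{Introduction}

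Three kinds of universality are expected of a large, well-connected quantum graph. Its eigenvalues should be spaced like those of the Gaussian Orthogonal Ensemble (GOE). This is the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}, brought to graphs by Kottos and Smilansky \cite{KS}. Its eigenfunctions should behave like Berry's random waves \cite{Berry,GKP}. Finally, its nodal counts should fluctuate in a universal way, a prediction that Gnutzmann, Smilansky and Weber \cite{GSW} based on the random wave model. Alon, Band and Berkolaiko \cite{ABB} made nodal statistics rigorous by using the torus of Barra and Gaspard \cite{BG}, and later stated a nodal conjecture as a member of the same family \cite{ABB2}. In this paper we use that torus to address the first two predictions.

The evidence for them is strong, but mostly not rigorous. The supersymmetric derivations \cite{GA,PW,GKP} rely on uncontrolled saddle point approximations, and star graphs show that some hypothesis is needed \cite{BK}. The closest rigorous work in the literature on quantum graphs is by Maltsev and Osman \cite{MO}. They obtain the random matrix variance of mesoscopic linear statistics for two ensembles of random graphs with non-Neumann vertex conditions. For discrete operators, GOE statistics are known for L\'evy matrices \cite{ALY} and for random regular graphs \cite{BH,HHW,OAI}. Those results use independent entries or the randomness of the graph.

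Our graphs are deterministic and carry Neumann conditions. We prove GOE statistics under a single condition on the connectivity: the graph has a spanning regular subgraph, of degree comparable to the maximal degree, whose normalized nontrivial eigenvalues tend to zero. This covers every rate of growth of the degree, and the graph itself need be neither regular nor pseudorandom.

The proof uses no Dyson Brownian motion and no loop equations. A large graph contains many vertices whose edges happen to have any prescribed phases, so prescribing the phases at one more vertex does not change the statistics. Once the eigenfunctions are known to be delocalized, such a vertex can be made to act as a Gaussian perturbation of rank one. Many such perturbations together imitate a Cauchy random matrix, and a Green function perturbed by a Cauchy matrix has an exactly computable law.

Several ingredients have earlier sources. The cavity equation goes back to \cite{AAT}, delocalization by resonances to \cite{AW1}, and the Cauchy law for Herglotz functions is discussed in \cite{AW2}. The algebra of Cauchy matrices is due to Hua \cite{Hua} and Brouwer \cite{Br}. The invariance of sine processes under rank-one steps appears in \cite{NV}; our argument runs in the converse direction. Reading a spectrum from minors follows \cite{BO,KG}.

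\section{Definitions and Main Results}

Let $\Gamma$ be a finite simple graph with $V$ vertices and $E$ edges, of lengths $\vec l=(l_e)$ and total length $\L$. Write $\hat l_e=El_e/\L$ for the length relative to the mean. We consider the operator $-d^2/dx^2$ with Neumann conditions: functions are continuous, and their outgoing derivatives sum to zero at each vertex. Its eigenvalues are $k_j^2$, and the $k_j$ have mean spacing $\pi/\L$.

\subsection{Well-connected graphs}

\begin{definition}\label{def}
A sequence $\Gamma_n$ of metric graphs is \emph{well connected} if there are a constant $C_0$ and numbers $\lambda_n\to0$ such that
\begin{enumerate}
\item $\Gamma_n$ has a spanning $d_n$-regular subgraph, the \emph{core}, whose adjacency matrix has all eigenvalues but the largest in $[-\lambda_nd_n,\lambda_nd_n]$;
\item every vertex of $\Gamma_n$ has degree at most $C_0d_n$;
\item $\hat l_e\le C_0$ for every edge.
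\end{enumerate}
\end{definition}

The traces of the adjacency matrix and its square show that $V\to\infty$ and $d_n\to\infty$. Possible cores include complete graphs, Paley graphs and non-bipartite Ramanujan graphs of growing degree. To any of them one may add $O(d_n)$ arbitrary edges at each vertex.

\subsection{Main Results}

Let $\Sine$ be the bulk limit of the GOE eigenvalues, scaled to unit density. It is also the limit of the eigenphases of the Circular Orthogonal Ensemble (COE) \cite{For}. Point configurations carry the vague topology.

\begin{theorem}\label{thm:goe}
Let $\Gamma_n$ be well connected, with rationally independent lengths. For every bounded continuous function $F$ of a point configuration,
\begin{equation}\label{eq:goe}
\lim_{n\to\infty}\ \lim_{T\to\infty}\frac1T\int_0^T
F\Big(\sum_j\delta_{(k_j-k)\L/\pi}\Big)\,dk=\E F(\Sine).
\end{equation}
Moreover, the distribution of the spacings $(k_{j+1}-k_j)\L/\pi$ of $\Gamma_n$ converges to the GOE spacing distribution.
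\end{theorem}

Since the sequence is arbitrary, the convergence is uniform: for fixed $C_0$, every graph with a small enough $\lambda$ has statistics close to GOE, however large it is compared with its degree.

\begin{theorem}\label{thm:wave}
Under the same assumptions, fix $r\ge1$. Choose an eigenfunction $f$ of $\Gamma_n$ uniformly among the first $J$, and independent uniform vertices $v_1,\dots,v_r$. As $J\to\infty$ and then $n\to\infty$, the lines in $\R^r$ spanned by
\[
\big(f(v_1),\dots,f(v_r)\big)\qquad\text{and}\qquad
\big(\sqrt{y_1}\,\zeta_1,\dots,\sqrt{y_r}\,\zeta_r\big)
\]
have asymptotically the same law. Here $y_1,\dots,y_r$ are the local densities of states defined in Section~\ref{sec:waveproof}, the variables $\log y_a$ are tight, and the $\zeta_a$ are independent standard Gaussians, independent of the $y_a$.
\end{theorem}

\begin{remark}
Local amplitudes of this kind also occur for L\'evy matrices \cite{ALM}; we do not identify their limiting law. We obtain no rate of convergence and no exact limit at fixed degree. The conjecture of \cite{ABB2} on the nodal surplus concerns a finer scale than Theorem~\ref{thm:wave} and is not settled here.
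\end{remark}

Section~\ref{sec:green} replaces the average over $k$ by an average over a torus and collects the properties of the resulting Green function. Section~\ref{sec:deloc} proves delocalization on the scale of the level spacing. Section~\ref{sec:cauchy} identifies the law of the Green function, and Section~\ref{sec:proofs} deduces both theorems. Two lemmas on sampled matrices are proved in Appendix~\ref{app}.

We suppress the index $n$. Constants $C$ do not depend on it, and $o_P(1)$ denotes convergence to zero in probability. Since all our claims may be checked along subsequences, we pass to subsequences whenever a tight family needs a limit.

\section{The Green function on the torus}\label{sec:green}

\subsection{The torus flow and the vertex matrix}

For $\kappa\in\R^E$ and an edge $e=uv$ put
\[
M_e=\tfrac12\tan\tfrac{\kappa_e}2\,(\delta_u+\delta_v)(\delta_u+\delta_v)^T
-\tfrac12\cot\tfrac{\kappa_e}2\,(\delta_u-\delta_v)(\delta_u-\delta_v)^T,
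\qquad H=\frac1d\sum_eM_e .
\]
Suppose that no coordinate of $\kappa=k\vec l$ lies in $\pi\mathbb Z$. The edgewise solution of $-f''=k^2f$ with given vertex values satisfies the Neumann conditions exactly when these values lie in $\ker H$. Split the form $\int|f'|^2-k^2|f|^2$ between such solutions and functions vanishing at the vertices. This shows that the number of eigenvalues below $k^2$ is $\N(k\vec l)$, where
\[
\N(\kappa)=\sum_e\lfloor\kappa_e/\pi\rfloor+n_+(H(\kappa))
\]
and $n_\pm$ counts positive or negative eigenvalues. The function $\N$ is nondecreasing in each coordinate, because $M_e$ increases between its poles and crossing a pole lowers $n_+$ by at most one.

Let $\PP(\kappa)$ be the configuration of those $t\in\R$ for which $\kappa+\pi t\vec l/\L$ solves the secular equation $\det(I-e^{i\boldsymbol\kappa}S)=0$ of \cite{KS,ABB}, counted with multiplicity. It depends continuously on $\kappa$. From now on $\kappa$ is uniform on the torus $(\R/2\pi\mathbb Z)^E$. By Weyl's equidistribution theorem, the inner limit in \eqref{eq:goe} equals $\E F(\PP)$. Almost surely $\PP((0,t])=\N(\kappa+\pi t\vec l/\L)-\N(\kappa)$. Since $\N(\kappa)-\sum\kappa_e/\pi$ is bounded and periodic,
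\begin{equation}\label{eq:weyl}
\E\,\PP((0,t])=\E\,\PP([-t,0))=t .
\end{equation}

\subsection{Averaging over the torus}

With $z_e=e^{i\kappa_e}$ we have $\tan\frac{\kappa_e}2=i\frac{1-z_e}{1+z_e}$ and $-\cot\frac{\kappa_e}2=i\frac{1+z_e}{1-z_e}$. So $H$ extends holomorphically to the open polydisc, with positive definite imaginary part. At $z_e=0$ the matrix $M_e$ equals $i(\delta_u\delta_u^T+\delta_v\delta_v^T)$. In particular $H=iD$ at $z=0$, where $D$ is diagonal and $1\le D\le C_0$.

\begin{lemma}\label{lem:hol}
Let $\Phi$ be a rational function of $z$, holomorphic in the open polydisc.
\begin{enumerate}
\item[(a)] If $\Phi$ is bounded, then $\E\Phi=\Phi(0)$. If also $\Re\Phi(0)=0$, then $\P(|\Phi|>s)\le C\,\E|\Im\Phi|/s$.
\item[(b)] If $\Im\Phi\ge0$, then $\P(|\Phi|\ge s)\le2|\Phi(0)|/s$. If also $\Phi$ is real on the torus, it has the Cauchy law with centre $\Re\Phi(0)$ and width $\Im\Phi(0)$.
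\end{enumerate}
The same holds conditionally on some of the phases, with only the other $z_e$ set to zero.
\end{lemma}

\begin{proof}
In (a), apply the mean value property and Kolmogorov's weak type inequality for conjugate functions \cite[Ch.~III]{Kat} to $\zeta\mapsto\Phi(\zeta z)$, and average over $z$. In (b), the bounded function $\Phi/(\Phi+is)$ has nonnegative real part, which is at least $1/2$ where $|\Phi|\ge s$. Apply the mean value property to it, and to $e^{it\Phi}$ for $t>0$.
\end{proof}

The matrix $H$ is almost surely invertible. Write its eigenvalues as $-\mu_j/V$, and take real orthogonal eigenvectors with $|\chi_j|^2=V$. For $0\le K\le V$ define
\[
G_K=-\Big(H+\frac{iK}V\Big)^{-1}=\sum_j\frac{\chi_j\chi_j^T}{\mu_j-iK},
\qquad G=G_0,\qquad Y_K=\Im G_K=\frac KV\,G_K^*G_K .
\]
For a real $V\times r$ matrix $p$, whose columns we call \emph{probes}, write $G_K[p]=p^TG_Kp$. Let $p$ be a deterministic unit vector. By Lemma~\ref{lem:hol}, $G_K[p]$ and $1/G_K[p]$ are tight, uniformly in $p$ and $K$, and $\E\,Y_K[p]\le1$. By polarization, $G_K[p]$ is tight for any bounded family of probes. Stieltjes inversion of $\E(H+w)^{-1}=(iD+w)^{-1}$, $\Im w>0$, gives for $\varphi\ge0$
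\begin{equation}\label{eq:wegner}
\E\sum_j(p^T\chi_j)^2\varphi(\mu_j)\le\frac{|p|^2}\pi\int\varphi,
\qquad
\E\sum_j\varphi(\mu_j)\le\frac1\pi\int\varphi .
\end{equation}
In particular, $\max_j|\mu_j|^{-1}$ and the number of $\mu_j$ in a fixed interval are tight.

\subsection{Sampling from a neighbourhood}

The eigenvalue condition on the core is used through one inequality. If $q$ is a function from the vertices to a Hilbert space, with mean $\bar q$, then
\begin{equation}\label{eq:mix}
\sum_v\Big\|\frac1d\sum_{u\sim v}q_u-\bar q\Big\|^2\le\lambda^2\sum_u\|q_u\|^2,
\end{equation}
where $u\sim v$ denotes adjacency in the core.

Call a random vertex \emph{spread} if it is chosen independently of $\kappa$ and takes each value with probability at most $C/V$. The endpoints of an edge chosen with probability $l_e/\L$ are spread.

\begin{lemma}\label{lem:off}
Let $o$ and $v$ be spread, and possibly dependent. Let $u$ be either a uniform core neighbour of $v$, given $(o,v)$, or a spread vertex independent of $o$. Then for $1\le K\le V$,
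\[
\P(|G_K(o,u)|>s)\le C(K^{-1/2}+\lambda)^{1/2}/s+C/d .
\]
\end{lemma}

\begin{proof}
We have $V^{-1}\sum_w|G_K(o,w)|^2=Y_K(o,o)/K$, which settles the independent case. In the other case write $Y=Y_K$ and $Q(o,u)=Y(o,u)^2/\sqrt{Y(o,o)Y(u,u)}$. By Schur's product theorem, $Q(o,u)=\langle q_o,q_u\rangle$ for vectors with $\|q_u\|^2=Y(u,u)$. Since $Q\le|G_K|$ entrywise, $\langle q_o,\bar q\rangle\le(Y(o,o)/K)^{1/2}$. Hence \eqref{eq:mix} gives $\E Q(o,u)\le K^{-1/2}+C\lambda$. By the Cauchy--Schwarz inequality, $\E|Y(o,u)|\le(\E Q(o,u))^{1/2}$. When $o\ne u$, the function $G_K(o,u)$ vanishes at $z=0$, and Lemma~\ref{lem:hol}(a) applies. Finally $\P(o=u)\le1/d$.
\end{proof}

\begin{lemma}\label{lem:couple}
Give the vertices labels in a fixed complete separable metric space, depending on $\kappa$, such that the label of a uniform vertex is tight. Let $v$ be spread. Given $(\kappa,v)$, a uniform core neighbour of $v$ can be coupled with a uniform vertex so that their labels are at distance $o_P(1)$.
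\end{lemma}

\begin{proof}
By tightness we may round the labels to $M$ values, with an error that is small in probability for large $M$. Apply \eqref{eq:mix} to their indicator vectors. The two distributions of rounded labels are then at mean total variation distance at most $C\sqrt M\lambda$, which tends to zero.
\end{proof}

\section{Delocalization}\label{sec:deloc}

\subsection{Resonant edges and the cavity equations}

Let $e=uv$. Write $\kappa_e=\vartheta$ or $\kappa_e=\vartheta+\pi$ with $-\pi/2\le\vartheta<\pi/2$, and put $\eps_e=-1$ or $\eps_e=1$ accordingly. With
\[
x_e=-2d\tan(\vartheta/2),\qquad\phi_e=\delta_v+\eps_e\delta_u,\qquad\bar\phi_e=\delta_v-\eps_e\delta_u,
\]
we have
\begin{equation}\label{eq:edge}
\frac1dM_e=\frac1{x_e}\phi_e\phi_e^T-\frac{x_e}{4d^2}\bar\phi_e\bar\phi_e^T .
\end{equation}
The sign $\eps_e$ is uniform and independent of $x_e$, which has density $[\pi d(1+x^2/4d^2)]^{-1}$ on $[-2d,2d]$. Given a fixed $R$, call $e$ \emph{resonant} if $|x_e|\le R$. This has probability $(2R/\pi+o(1))/d$, and $x_e$ is then asymptotically uniform on $[-R,R]$. For an unconditioned edge, or one conditioned to be non-resonant, $M_e/d=o_P(1)$.

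Let $v$ be spread. Obtain $\kappa'$ from $\kappa$ by resampling the resonant core edges at $v$, conditioned to be non-resonant. Primes will refer to $\kappa'$. The law of $(\kappa',v)$ is that of $(\kappa,v)$ conditioned on an event whose probability stays positive. So tightness and convergence in probability carry over from $\kappa$ to $\kappa'$; we call this \emph{contiguity}.

Given $(\kappa',v)$, and up to $o(1)$ in total variation, the number $m$ of erased edges $vu_1,\dots,vu_m$ is Poisson with mean $2R/\pi$. Their endpoints $u_j$, signs $\eps_j$ and values $x_j\in[-R,R]$ are independent and uniform.

Now let $K\to\infty$ with $n$, and put
\[
g_u=G_K(u,u),\qquad F_u=\sqrt{K/V}\,G_K\delta_u,\qquad\rho_u=|F_u|=\sqrt{Y_K(u,u)} .
\]
Let $\Lambda=\{v,u_1,\dots,u_m\}$, $g_j=g'_{u_j}$ and $\rho^*=\max_{u\in\Lambda}\rho'_u$. The difference $H-H'$ is supported on $\Lambda$ and equals $\sum_jx_j^{-1}\phi_j\phi_j^T+o_P(1)$. By Lemma~\ref{lem:off} and contiguity, $G_K'$ is diagonal on $\Lambda$ up to $o_P(1)$.

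The resolvent identity is a finite linear system. In the limit its determinant is a nonzero polynomial in the variables $1/x_j$, with coefficients independent of them, so it is almost surely nonzero. We may therefore solve the system with errors $o_P(1)$. For $f=G_Kp$ it reads $f=G'_K(p+\sum t_j\phi_j)$ with $x_jt_j=f(v)+\eps_jf(u_j)$. Take $p=\delta_v$, or $p=\delta_v\pm\delta_o$ with a spread vertex $o\ne v$. Then $f(u_j)=\eps_jg_jt_j+o_P(1)$, and so
\begin{equation}\label{eq:cav0}
t_j=\frac{f(v)}{x_j-g_j}+o_P(1),\qquad f(u_j)=\frac{\eps_jg_j}{x_j-g_j}f(v)+o_P(1).
\end{equation}
The choice $p=\delta_v$ gives
\begin{align}
-\frac1{g_v}&=-\frac1{g_v'}+\sum_j\frac1{x_j-g_j}+o_P(1),\label{eq:cav1}\\
\frac{F_v}{g_v}&=\frac{F'_v}{g'_v}+\sum_j\frac{\eps_jF'_{u_j}}{x_j-g_j}+o_P(\rho^*).\label{eq:cav2}
\end{align}
If $w$ is an independent uniform vertex, then $G_K'(u,w)=o_P(1)$ for $u\in\Lambda$. Hence
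\begin{equation}\label{eq:cav3}
g_w=g'_w+o_P(1),\qquad F_w=F'_w+o_P(\rho^*).
\end{equation}

\subsection{The local density of states is positive}

\begin{proposition}\label{prop:pos}
Let $1\le K\le V$ depend on $n$ in any way. If $v$ and $o\ne v$ are spread, then $1/Y_K(v,v)$ and $1/Y_K[\delta_v\pm\delta_o]$ are tight.
\end{proposition}

\begin{proof}
We have $Y_{K'}\le(K'/K)Y_K$ for $K'\ge K$. A counterexample would thus remain one after increasing $K$ slowly enough, so we may assume $K\to\infty$. In the first three steps $v$ is uniform, which is enough for the first claim.

\emph{Step 1: the $\rho_u$ share a common scale.}
Divide \eqref{eq:cav2} by $\rho^*$. Pass to a limit in law of $m$, $g'_v$, the $g_j$ and the Gram matrix of the vectors $F'_u/\rho^*$, $u\in\Lambda$. The right side becomes a rational function of the $x_j$, with coefficients independent of them. It does not vanish identically, since one of the vectors has norm one and the functions $1$ and $1/(x_j-g_j)$ are linearly independent. So it is almost surely nonzero, and $\rho^*/\rho_v$ is tight.

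Label each vertex by the fraction of vertices with a larger value of $\rho$. Lemma~\ref{lem:couple} gives
\[
\P\big(\rho'_w>\max_j\rho'_{u_j}\big)\le\E\frac1{m+1}+o(1)\le\frac\pi{2R}+o(1).
\]
Since $R$ is arbitrary, \eqref{eq:cav3} shows that $\rho_w/\rho_v$ is tight.

Define $\theta>0$ by $V^{-1}\sum_u\rho_u/(\rho_u+\theta)=1/2$. At least a third of the $\rho_u$ are at most $3\theta$, and at least a third are at least $\theta/3$. Hence $\log(\rho_v/\theta)$ is tight.

\emph{Step 2: the limiting equations.}
The empirical distribution of the pairs $(g_u,\rho_u/\theta)$ converges in law to a random probability measure $\nu$ on $\{\Im g\ge0,\ g\ne0\}\times(0,\infty)$. By contiguity $\rho^*/\theta'$ is tight. So \eqref{eq:cav3} shows that $\theta/\theta'\to1$ and that the empirical distribution for $\kappa'$ has the same limit $\nu$. Let $(g,\rho)$ be the joint limit of $(g_v,\rho_v/\theta)$. Its conditional law given $\nu$ is $\nu$, and the law of $\nu$ does not depend on $R$.

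By Lemma~\ref{lem:couple} and \eqref{eq:cav1}, for each $R$ we can write
\begin{equation}\label{eq:rde}
-\frac1g=\Sigma+\sum_j\frac1{x_j-g_j},\qquad\Im\Sigma\ge0 .
\end{equation}
Here, given $(\nu,\Sigma)$, the triples $(x_j,g_j,\rho_j)$ form a Poisson process with intensity $\pi^{-1}1_{|x|\le R}\,dx\,d\nu$. For any two vectors, $|a+b|\ge|b|$ or $|a-b|\ge|b|$. Applied to the random signs in \eqref{eq:cav2}, this gives
\begin{equation}\label{eq:half}
\P\Big(\rho\ge|g|\max_j\frac{\rho_j}{|x_j-g_j|}\ \Big|\ \nu,\Sigma,(x_j,g_j,\rho_j)_j\Big)\ge\frac12 .
\end{equation}

\emph{Step 3: $g$ is not real.}
Let $\Omega$ be the event $\nu(\Im g>0)=0$. On $\Omega$ all terms in \eqref{eq:rde} are real. Consider the event that $m=2$ and $|g_1|,|g_2|<R$. Given $\nu$, it has positive probability for large $R$. The pair $s_j=1/(x_j-g_j)$ has a positive continuous density wherever $|s_1|$ and $|s_2|$ are large, and the line $\Sigma+s_1+s_2=0$ crosses this region. So $|g|\rho_1|s_1|=\rho_1|s_1|/|\Sigma+s_1+s_2|$ has infinite conditional mean. By \eqref{eq:half}, $\int\rho\,d\nu=\infty$ almost surely on $\Omega$.

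On $\Omega$ and given $\nu$, the number of $j$ with $\rho_j/|x_j-g_j|>s$ is Poisson. As $R\to\infty$, its mean tends to $\frac2{\pi s}\int\rho\,d\nu=\infty$. By \eqref{eq:half} again, $\P(\rho/|g|>s)\ge\P(\Omega)/2$ for every $s$. Since $\rho/|g|$ is finite, $\P(\Omega)=0$.

By \eqref{eq:rde}, $g$ can be real only if every $g_j$ is. Given $\nu$, this has probability $\exp(-\frac{2R}\pi\nu(\Im g>0))$, which tends to zero as $R\to\infty$. So $\Im g>0$ almost surely, which is the first claim.

\emph{Step 4: two vertices.}
Let $p=\delta_v\pm\delta_o$ and $f=G_Kp$. Pass to a limit in law, and consider the event that the limit of $Y_K[p]$ is zero. Since $Y_K$ is positive semidefinite, the limits of $f(v)$ and of the $f(u_j)$ are real on this event. By the first claim and contiguity, $g_j/(x_j-g_j)$ is not real. So \eqref{eq:cav0} forces $f(v)=0$ unless $m=0$. As $R$ is arbitrary, $f(v)=0$ almost surely on the event, and likewise $f(o)=0$. Then $G_K[p]$ has limit zero there. Because $1/G_K[p]$ is tight, the event has probability zero.
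\end{proof}

\subsection{Uniform integrability}

\begin{proposition}\label{prop:ui}
For a uniform vertex $v$, the variables $Y_1(v,v)$ are uniformly integrable.
\end{proposition}

\begin{proof}
We first treat edges. Let $e=uv$ be a uniform core edge, conditioned to be resonant, and put $Z=x_e^{-2}Y_1[\phi_e]$. Let $\gamma$ be the value of $G_1[\phi_e]$ when $\kappa_e$ is replaced by an independent unconditioned phase and $\phi_e$ is kept fixed. Adding $x^{-1}\phi\phi^T$ to $H$ changes $G_1[\phi]$ from $\gamma$ to $-x+x^2/(x-\gamma)$. Hence
\[
Z=\Im\frac1{x_e-\gamma}+o_P(1).
\]
The same formula at $z_{e'}=0$ for all $e'\ne e$, together with Lemma~\ref{lem:hol}(a), gives
\[
\E[Z\mid e,\kappa_e]=\Im\frac1{x_e-\gamma_0}+o(1),\qquad\gamma_0=i(D_u^{-1}+D_v^{-1}),
\]
uniformly for $|x_e|\le R$. Pass to a limit in law of $(\gamma,\gamma_0)$, and set
\[
\Delta(R)=\int_{-R}^R\E\Big[\Im\frac1{x-\gamma_0}-\Im\frac1{x-\gamma}\Big]dx .
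\]
By Fatou's lemma, $\Delta$ is nonnegative and nondecreasing. By Proposition~\ref{prop:pos}, $\Im\gamma>0$ almost surely. So both terms integrate to $\pi$ over $\R$, and $\Delta\equiv0$. Thus $Z$ converges in law together with its mean, and is uniformly integrable. It follows that for each $R$ the sum $U$ of $Y_1[\phi_e]$ over the resonant core edges at $v$ is uniformly integrable.

Now fix an integer $m$ and a set of $\lfloor d/2\rfloor$ core edges at each vertex. Choose $R$ so that, with probability at least $1-1/m$, this set at $v$ contains $m$ resonant edges $e_a=vu_a$. Call this event $\Omega$. On it, $\delta_v=m^{-1}\sum\phi_{e_a}-b$ with $|b|^2=1/m$. Therefore
\[
Y_1(v,v)\le\frac2mU+2\,Y_1[b]\,1_\Omega+Y_1(v,v)\,1_{\Omega^c}.
\]
Condition on $v$ and on the phases in its set. Setting the other $z_e$ to zero leaves $\Im H\ge1/2$, so the conditional mean of $Y_1$ is at most $2I$. The last two terms thus have total mean at most $6/m$. Since $m$ is arbitrary, the claim follows.
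\end{proof}

\section{The law of the Green function}\label{sec:cauchy}

Throughout this section $p$ is a deterministic $V\times r$ matrix, with $r$ fixed and $\|p\|$ bounded. We write $X\simeq X'$ if the bounded Lipschitz distance between the laws of $X$ and $X'$ tends to zero. As the sequence $p$ is arbitrary, our results are uniform in $p$. They therefore extend to random probes of tight norm that are independent of $\kappa$.

\subsection{Cauchy matrices}

The standard Cauchy matrix $\mathbf C$ is a real symmetric $r\times r$ matrix with density proportional to $\det(1+\mathbf C^2)^{-(r+1)/2}$. It is orthogonally invariant, and its Cayley transform is a COE matrix. Hence, as $r\to\infty$, the extreme eigenvalues of $\pi\mathbf C/r$ converge to the reciprocals of the points of $\Sine$.

For a complex symmetric $Z$ with $\Im Z\ge0$, let $\Cau(Z)$ be the law of $\Re Z+(\Im Z)^{1/2}\mathbf C(\Im Z)^{1/2}$. It depends continuously on $Z$. If $B\sim\Cau(Z)$, then \cite{Hua,Br}
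\begin{equation}\label{eq:mob}
A_0+A^TBA\sim\Cau(A_0+A^TZA),\qquad-B^{-1}\sim\Cau(-Z^{-1}).
\end{equation}
Here $A_0$ is real symmetric, $A$ is real and may be rectangular, and the second formula assumes $\Im Z>0$. When $Z$ is random, $\Cau(Z)$ denotes the mixture.

\subsection{Sparse probes}

Let $v$ be uniform. Take $m$ independent uniform core neighbours $u_a$ of $v$, independent uniform vertices $w_a$, and independent signs $\eps_a$. Put
\[
b=m^{-1/2}\sum_a\eps_a\delta_{u_a},\qquad b^*=m^{-1/2}\sum_a\eps_a\delta_{w_a}.
\]
Let $\xi$ be an independent centred Gaussian vector with covariance $I/V$.

\begin{lemma}\label{lem:sparse}
{\rm(a)} For fixed $m$, the $u_a$ and $w_a$ can be coupled, given $(\kappa,v)$, so that $G[b,p]-G[b^*,p]=o_P(1)$.

{\rm(b)} The distance between the laws of $G[b^*,p]$ and $G[\xi,p]$ tends to zero as $n\to\infty$ and then $m\to\infty$.
\end{lemma}

\begin{proof}
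(a) Write
\[
G=\Re G_K+\sum_j\frac{K^2\chi_j\chi_j^T}{\mu_j(\mu_j^2+K^2)} .
\]
Consider an entry $(u_a,u_{a'})$ or $(w_a,w_{a'})$ with $a\ne a'$, and let $n\to\infty$ and then $K\to\infty$. The first term is small in probability by Lemma~\ref{lem:off}. The terms with $|\mu_j|>K^2$ are small by \eqref{eq:wegner}. What remains has a tight number of terms with tight coefficients. Now apply Lemma~\ref{lem:couple}, labelling $u$ by $G(u,u)$, $p^TG\delta_u$ and $(\chi_j(u))_{|\mu_j|\le K^2}$. Then let $K$ grow slowly.

(b) Put $\bar g=V^{-1}\tr G=\sum_j1/\mu_j$. By Proposition~\ref{prop:ui},
\[
\frac1m\sum_aY_1(w_a,w_a)-\frac1V\tr Y_1\to0
\]
in $L^1$ as $m\to\infty$, uniformly in $n$. By Lemma~\ref{lem:hol}(a), the same difference for $G_1$ tends to zero in probability. We also have
\[
|G(w,w)-\Re G_1(w,w)|\le Y_1(w,w)/\min_j|\mu_j|,
\]
so the law of large numbers applies to $G-\Re G_1$ as well. Hence the terms $a=a'$ of $G[b^*]$ sum to $\bar g$, up to an error that vanishes in probability.

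In the other terms of $G[b^*]$, and in $p^TGb^*$, the eigenvalues with $|\mu_j|>J$ contribute $O(1/J)$ in mean square, by \eqref{eq:wegner}. For $|\mu_j|\le J$ we have $\chi_j(w)^2\le(1+J^2)Y_1(w,w)$, which is uniformly integrable. So, given $\kappa$, the law of large numbers applies to $m^{-1}\sum_a\chi_j(w_a)^2$, and Lindeberg's theorem applies to the vector $(\chi_j^Tb^*)_j$, whose covariance is the identity. Jointly with $\kappa$, the pair $(G[b^*],p^TGb^*)$ is therefore close in law to
\[
\Big(\bar g+\sum_{|\mu_j|\le J}\frac{\zeta_j^2-1}{\mu_j},\ \sum_{|\mu_j|\le J}\frac{\zeta_j\,p^T\chi_j}{\mu_j}\Big),
\]
with independent standard Gaussians $\zeta_j$. Taking $\zeta_j=\chi_j^T\xi$, the same expression approximates $(G[\xi],p^TG\xi)$, with the same bound on the remainder.
\end{proof}

\subsection{Invariance under perturbations of rank one}

For a real $h\ne0$ and a vector $q$, the matrix $-p^T(H+hqq^T)^{-1}p$ equals
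\[
\Psi_h(G[q,p])=G[p]+\frac{p^TGq\;q^TGp}{h^{-1}-G[q]} .
\]
If $q$ is independent of $\kappa$ and $|q|\to1$, then $G[q]$ is Cauchy with width bounded below, by Lemma~\ref{lem:hol}(b). So $\Psi_h$ is almost surely continuous at all the limits that occur below.

\begin{proposition}\label{prop:inv}
For every fixed $h\ne0$ we have $\Psi_h(G[\xi,p])\simeq G[p]$.
\end{proposition}

\begin{proof}
\emph{Step 1: conditioning at one vertex is invisible.}
Fix $R$. Let $\Omega_v$ be events that depend only on which edges at $v$ are resonant and on the phases of those edges, and whose probabilities are bounded below. Choose $v$ uniformly and condition $\kappa$ on $\Omega_v$. The resulting law of $\kappa$ has density $V^{-1}\sum_v1_{\Omega_v}/\P(\Omega_v)$.

The terms of this sum are independent for non-adjacent vertices. For adjacent vertices their covariance is $O(1/d)$, since the common edge is resonant with probability $O(1/d)$. The density thus has variance $O(1/V)$, and the law tends to the uniform one in total variation.

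We use two such conditionings. In this proof, $\kappa'$ is conditioned to have no resonant edge at $v$, in the core or outside it. Next fix an even $m$ and a small $t>0$, and let $R>2/t$. Obtain $\kappa^*$ from $\kappa'$ by choosing $m$ distinct core edges $vu_a$ at random and resampling them, conditioned on
\[
1/x_a\in(-1)^at-t^2/h+[0,t^3].
\]
Up to an event of probability $o(1)$, the vector $b=m^{-1/2}\sum(-1)^a\eps_a\delta_{u_a}$ is as in Lemma~\ref{lem:sparse}.

\emph{Step 2: the vertex acts as $hbb^T$.}
We claim that
\begin{equation}\label{eq:plant}
G^*[p]-\Psi_h(G'[b,p])\to0
\end{equation}
in probability, as $n\to\infty$, $R\to\infty$ and $t\to0$ in this order. Row $v$ of $p$ is $o_P(1)$, and the Green functions are tight by contiguity. So we may set this row to zero.

Write $H'=\left(\begin{smallmatrix}\Delta&c^T\\c&\tilde H\end{smallmatrix}\right)$, where the first index is $v$. By \eqref{eq:edge}, $\E|c|^2\le C/R$. The entry $\Delta$ is a sum of independent symmetric variables bounded by $1/R$, with total variance of order $1/R$. By the Berry--Esseen theorem, $|\Delta|$ is of order $R^{-1/2}$ in probability.

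Eliminate $v$ by a Schur complement. The two terms of \eqref{eq:plant} become the Green functions, on the probes $p$, of $\tilde H+W^*$ and $\tilde H+W'$, where
\[
W^*=\sum_a\frac{\delta_{u_a}\delta_{u_a}^T}{x_a}-\frac{(c+c_1)(c+c_1)^T}{\Delta+\sum_a1/x_a}+o_P(1),
\qquad W'=hbb^T-\frac{cc^T}\Delta,
\]
and $c_1=\sum_a\eps_a\delta_{u_a}/x_a$. We have $c_1=t\sqrt m\,b+O(t^2)$ and $\sum1/x_a=-mt^2/h+O(t^3)$. Hence $\|W^*-W'\|\to0$ in the stated limit. The range of $W^*-W'$ lies in the span of $c$ and the $\delta_{u_a}$, so its rank is at most $m+1$.

Condition on all the data at $v$, which determine $W^*$ and $W'$. Setting the other $z_e$ to zero gives $\Im\tilde H\ge1/2$. By Lemma~\ref{lem:hol}(b), the entries of both Green functions between any unit vectors determined by these data are tight, uniformly in $R$ and $t$. The resolvent identity expresses the difference in \eqref{eq:plant} through at most $m+1$ products of such entries, each multiplied by an eigenvalue of $W^*-W'$. This proves the claim.

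\emph{Step 3.}
By Step 1, $G^*[p]\simeq G[p]$. By Lemma~\ref{lem:sparse}(a), contiguity and Step 1,
\[
G'[b,p]\simeq G'[b^*,p]\simeq G[b^*,p].
\]
The last law involves neither $R$ nor $t$. So \eqref{eq:plant} gives $G[p]\simeq\Psi_h(G[b^*,p])$ for every even $m$. Let $m\to\infty$ and apply Lemma~\ref{lem:sparse}(b).
\end{proof}

\subsection{The Green function is a Cauchy matrix}

After a Cayley transform, the next theorem says that scattering from the graph follows a mixture of the Poisson kernels of random matrix theory \cite{Br}.

\begin{theorem}\label{thm:cauchy}
For every fixed $K>0$ we have $G[p]\simeq\Cau(G_K[p])$.
\end{theorem}

\begin{proof}
Let $\Xi=(\xi_1,\dots,\xi_k)$ consist of independent copies of $\xi$. For a real symmetric $k\times k$ matrix $B$, put $G^B=-(H+\Xi B\Xi^T)^{-1}$.

For a fixed invertible diagonal $B$ we have $G^B[p]\simeq G[p]$, by induction on $k$. Indeed, let $B'$ be $B$ without its last entry $h$. The induction hypothesis for the probes $(\xi_k,p)$ and Proposition~\ref{prop:inv} give
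\[
G^B[p]=\Psi_h(G^{B'}[\xi_k,p])\simeq\Psi_h(G[\xi_k,p])\simeq G[p].
\]
The law of $\Xi$ is invariant under right multiplication by orthogonal matrices, so this extends to every fixed invertible $B$. By dominated convergence it extends to an independent random $B$. We take $B\sim\Cau(iKk^{-1}I)$.

We have $G^B[p]=G[p]+p^TG\Xi\,(B^{-1}-G[\Xi])^{-1}\Xi^TGp$. Put
\[
A=G/V,\qquad u=Gp/\sqrt V,\qquad Q=\sqrt{V/k}\;\Xi^T,\qquad T=QAQ^T .
\]
By \eqref{eq:mob}, the conditional law of $G^B[p]$ given $(\kappa,\Xi)$ is exactly $\Cau(Z_k)$, where
\[
Z_k=G[p]+iK\,(Qu)^T(1-iKT)^{-1}Qu .
\]
On the other hand, $G_K[p]=G[p]+iK\,u^Tq$ with $q=(1-iKA)^{-1}u$. It remains to show that $Z_k-G_K[p]\to0$ in probability as $k\to\infty$, uniformly in $n$.

The quantities $\|u\|$, $\|A\|_{HS}$ and $\tr A$ are tight, by \eqref{eq:wegner} and Lemma~\ref{lem:hol}(b), and $\|q\|\le\|u\|$. The rows of $\sqrt k\,Q$ are independent standard Gaussian vectors $\gamma_1,\dots,\gamma_k$. For a fixed vector $q_0$, and given $\kappa$,
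\[
\E|QA(Q^TQ-1)q_0|^2=\E\Big|\frac1k\sum_l\gamma_1^TA(\gamma_l\gamma_l^T-1)q_0\Big|^2
\le\frac Ck\big(\|A\|_{HS}^2+(\tr A)^2\big)|q_0|^2 .
\]
To see the inequality, separate the term $l=1$; the others are centred and independent given $\gamma_1$. Consequently $(1-iKT)Qq=Qu+O_P(k^{-1/2})$. Since $\|(1-iKT)^{-1}\|\le1$,
\[
(Qu)^T(1-iKT)^{-1}Qu=u^TQ^TQq+O_P(k^{-1/2})=u^Tq+O_P(k^{-1/2}).\qedhere
\]
\end{proof}

By a diagonal argument, Theorem~\ref{thm:cauchy} holds with $K=K_n$ for some sequence $K_n\to\infty$, $K_n\le V$, simultaneously for all $r$ and all bounded probes. We fix such a sequence.

\section{Proofs of the main theorems}\label{sec:proofs}

We bound the eigenvalue counts from below by those of a Cauchy matrix. The two have the same mean, so the bound is an equality. For a self-adjoint $A$, let $\alpha_j^\pm(A)$ be the $j$-th largest positive eigenvalue of $\pm A$, or zero if there is none.

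\subsection{Counting with resonant edges}

Fix $R$, and let $\Res$ be the set of all resonant edges of $\Gamma$. Let $\Phi$ have columns $\phi_e$, and put $X=\diag(x_e)$ and $\hat L=\diag(\hat l_e)$, for $e\in\Res$. Define
\[
\mathcal W=X^{-1}+X^{-1}G[\Phi]X^{-1},\qquad A=c_*\hat L^{1/2}\mathcal W\hat L^{1/2},\qquad c_*=\pi d/E .
\]

\begin{lemma}\label{lem:count}
Let $d\ge R$ and $0<t\le E/(\pi C_0)$. Almost surely,
\[
\PP((0,t])\ge\#\{j:\alpha_j^+(A)>1/t\},\qquad\PP([-t,0))\ge\#\{j:\alpha_j^-(A)>1/t\}.
\]
\end{lemma}

\begin{proof}
Write $H=H_0+\Phi X^{-1}\Phi^T$ and $\mathbf B=\left(\begin{smallmatrix}H_0&\Phi\\\Phi^T&-X\end{smallmatrix}\right)$. Then $n_+(\mathbf B)=n_+(H)+n_-(X)$, and the lower right block of $\mathbf B^{-1}$ is $-\mathcal W$.

Increase each resonant phase until $x_e$ has dropped by $c_*t\hat l_e$. The bounds on $t$ and $d$ keep $x_e$ in $[-2d,2d]$. Since $|dx_e/d\kappa_e|\ge d$, the phase moves by at most $\pi tl_e/\L$. So $\PP((0,t])$ is at least the resulting increase of $\N$.

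Along the way $n_-(X)$ counts the poles that are crossed, so $\N$ increases by as much as $n_+(\mathbf B)$ does. By \eqref{eq:edge}, $H_0$ increases. Thus $\mathbf B$ increases by at least $P=0\oplus c_*t\hat L$. Finally, $n_+(\mathbf B+P)-n_+(\mathbf B)$ is at least the number of $s\in(0,1)$ at which $\mathbf B+sP$ is singular, with multiplicity. These are the $s$ for which $1/(st)$ is an eigenvalue of $A$. The second inequality follows by decreasing the phases.
\end{proof}

By \eqref{eq:weyl}, and since $A$ has at most $E$ eigenvalues,
\begin{equation}\label{eq:tail}
\E\,\#\{\text{eigenvalues of $A$ of modulus}>1/t\}\le Ct\qquad\text{for all }t>0 .
\end{equation}

\subsection{Minors on resonant edges}

Let $\ell=\sum_{e\in\Res}\hat l_e$. Its mean is $(2R+o(1))/c_*\to\infty$, and its variance is at most $C_0$ times its mean. So $c_*\ell\to2R$ in probability. Give $\Res$ the probability measure $\hat l_e/\ell$. The integral operator with kernel $c_*\ell\,\mathcal W$ then has the same eigenvalues as $A$.

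Sample $e_1,\dots,e_r$ from this measure, and let $\mathcal W_r$ be the corresponding minor of $\mathcal W$. Since $\ell/\E\ell\to1$, the following procedure gives the same joint law, up to $o(1)$ in total variation. Take a uniform $\kappa^0$. Choose the $e_a$ independently with probabilities $l_e/\L$, and resample their phases conditioned to be resonant.

Let $\Phi_r$ and $X_r$ refer to these edges. Then $H=H^0+\Phi_rX_r^{-1}\Phi_r^T+o_P(1)$, and the resolvent identity gives
\[
\mathcal W_r=\big(X_r-G^0[\Phi_r]\big)^{-1}+o_P(1).
\]
The probes $\Phi_r$ are independent of $\kappa^0$, so Theorem~\ref{thm:cauchy} applies. By Lemma~\ref{lem:off}, $G^0_{K_n}[\Phi_r]$ is asymptotically diagonal. Along a subsequence its diagonal entries converge in law to an exchangeable sequence $\gamma_1,\gamma_2,\dots$, whose law does not depend on $R$. By Proposition~\ref{prop:pos}, $\Im\gamma_a>0$. Now \eqref{eq:mob} gives
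\begin{equation}\label{eq:minor}
\mathcal W_r\ \longrightarrow\ \Cau\Big(\diag\frac1{x_a-\gamma_a}\Big)\qquad\text{in law},
\end{equation}
where the $x_a$ are independent, uniform on $[-R,R]$, and independent of the $\gamma_a$.

\subsection{Proof of Theorem~\ref{thm:goe}}

Let $T_r$ be the matrix $c_*\ell\,\mathcal W_r/r$ with its diagonal set to zero. By \eqref{eq:minor}, it converges in law to the matrix with off-diagonal entries $\sqrt{y_ay_b}\,\mathbf C_{ab}/r$, where $y_a=2R\,\Im(x_a-\gamma_a)^{-1}$.

By de Finetti's theorem, $r^{-1}\sum y_a$ converges to a conditional mean $\bar y$ of $\int_{-R}^R\Im(x-\gamma_1)^{-1}dx$. This integral increases to $\pi$ as $R\to\infty$, so $\bar y\to\pi$ in probability. Let $\pm s_1^\pm,\pm s_2^\pm,\dots$ be the positive and negative points of $\Sine$, ordered by modulus. By Lemma~\ref{lem:A2}, the numbers $\alpha_j^\pm(T_r)$ converge jointly in law to $1/s_j^\pm$, as $n$, $r$ and $R$ tend to infinity in this order.

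Order the points $\pm\tau_j^\pm$ of $\PP$ in the same way. By \eqref{eq:weyl}, the numbers $1/\tau_j^\pm$ are tight. Let $(\eta_j^\pm)$ be any subsequential limit in law. Lemma~\ref{lem:count} gives $1/\tau_j^\pm\ge\alpha_j^\pm(A)-o(1)$. By \eqref{eq:tail} and Lemma~\ref{lem:A1}, $\alpha_j^\pm(A)\ge\alpha_j^\pm(T_r)$ up to an error that vanishes in probability as $n\to\infty$ and then $r\to\infty$. Taking joint subsequential limits, we obtain a coupling in which
\[
\eta_j^\pm\ge1/s_j^\pm\qquad\text{for all }j .
\]
On the other hand, \eqref{eq:weyl} and Fatou's lemma give
\[
\E\,\#\{j:\eta_j^\pm>1/t\}\le t=\E\,\#\{j:s_j^\pm<t\}.
\]
So the two counts agree almost surely for every rational $t>0$, and $\eta_j^\pm=1/s_j^\pm$. Hence $\PP$ converges in law to $\Sine$, which proves \eqref{eq:goe}.

The spacing distribution $P_n$ of $\Gamma_n$ exists by \cite{BG,BW}. Counting the $k$ for which $(k,k+\pi t/\L]$ contains no eigenvalue gives
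\[
\P\big(\PP((0,t])=0\big)=\int(s-t)_+\,dP_n(s).
\]
These convex functions of $t$ converge to the corresponding function for $\Sine$. Their derivatives therefore converge, and so do the $P_n$. \qed

\subsection{Proof of Theorem~\ref{thm:wave}}\label{sec:waveproof}

We take $y_a=Y_{K_n}(v_a,v_a)$, evaluated at a uniform $\kappa$. Then $\log y_a$ is tight by Proposition~\ref{prop:pos}.

The graph has no loops, so generic eigenfunctions have density one \cite[Appendix~A]{ABB}. Their statistics are given by the Barra--Gaspard measure on the secular manifold \cite[Section~3.5]{ABB}. This measure is proportional to $\sum_el_e|\hat n_e|\,d\sigma$, where $\hat n$ is the unit normal and $d\sigma$ is the surface measure. Here $|\hat n_e|\,d\sigma$ is the pullback of Lebesgue measure under the map that forgets $\kappa_e$. That map is almost everywhere at most two-to-one, as the secular function has degree two in $z_e$.

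So choose $e$ with probability $l_e/\L$, choose the other phases uniformly, and solve for $\kappa_e$. Let $G^0$ be the Green function of $H-M_e/d$. On bounded probes it differs from the Green function of a uniform $\kappa$ by $o_P(1)$. Fix the sign $\eps_e$. By \eqref{eq:edge}, a null vector has the form $f=G^0(s\phi_e+s'\bar\phi_e)$, where
\[
x_es=\phi_e^Tf,\qquad s'=-\frac{x_e}{4d^2}\,\bar\phi_e^Tf .
\]
With probability tending to one, these equations have a solution with $x_e=G^0[\phi_e]+o_P(1)$ and $s'/s=o_P(1)$. The two signs give the two preimages. Hence, up to $o(1)$ in total variation, $\eps_e$ is an independent uniform sign and, after scaling, $f(v_a)=\delta_{v_a}^TG^0\phi_e+o_P(1)$.

Apply Theorem~\ref{thm:cauchy} to the probes $(\phi_e,\delta_{v_1},\dots,\delta_{v_r})$, indexed from $0$. The parameter is asymptotically diagonal by Lemma~\ref{lem:off}, so
\[
\big(f(v_a)\big)_a\simeq Y_{K_n}[\phi_e]^{1/2}\,\big(\sqrt{y_a}\;\mathbf C_{0a}\big)_a .
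\]
The common factor is bounded below in probability, by Proposition~\ref{prop:pos}. The vector $(\mathbf C_{0a})_{a=1}^r$ is nonzero, rotation invariant and independent of the $y_a$. Its direction is therefore that of a standard Gaussian vector. \qed

\appendix
\section{Eigenvalues of sampled matrices}\label{app}

Both lemmas follow the approach of \cite{KG}. We use the following consequence of a tail bound. If random numbers $\alpha_j$ satisfy $\E\,\#\{j:|\alpha_j|>1/t\}\le Ct$ for all $t>0$, then
\begin{equation}\label{eq:small}
\E\sum_{|\alpha_j|\le\delta}\alpha_j^2\le2C\delta .
\end{equation}

\begin{lemma}\label{lem:A1}
For each $n$, let $A$ be the integral operator of a random symmetric kernel on a random finite probability space, and assume \eqref{eq:tail}. Sample $r$ independent points. Let $T_r$ be the resulting matrix of kernel values, divided by $r$, with zero diagonal. Then every subsequence has a further one along which, for all $j$ and $\epsilon>0$,
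\[
\lim_{r\to\infty}\limsup_{n\to\infty}\P\big(\alpha_j^\pm(T_r)>\alpha_j^\pm(A)+\epsilon\big)=0 .
\]
\end{lemma}

\begin{proof}
Expand the kernel in orthonormal eigenfunctions. By \eqref{eq:small}, the eigenvalues of modulus at most $\delta$ contribute a matrix whose squared Hilbert--Schmidt norm has mean at most $2C\delta$.

Let $\omega_a$ be the vector of values of the other eigenfunctions at the $a$-th point. Then $\E|\omega_1|^2\le C/\delta$. Choose the subsequence so that $|\omega_1|^2$ converges in law for every rational $\delta$. The limit has finite mean, so for each $\epsilon'>0$
\[
\lim_r\limsup_n\ r\,\P(|\omega_1|^2\ge\epsilon'r)=0 .
\]
We may thus assume that $|\omega_a|^2<\epsilon'r$ for all $a$. Removing the diagonal then changes this part of the matrix by at most $\epsilon'\|A\|$ in norm, and $\|A\|$ is tight.

The matrix $r^{-1}\sum\omega_a\omega_a^T1_{|\omega_a|^2<\epsilon'r}$ has conditional mean at most $I$. Its mean square deviation from that mean is at most $\epsilon'C/\delta$. If it is bounded by $(1+\epsilon'')I$, then the min-max principle bounds each $\alpha_j^\pm$ of the sampled part, with its diagonal restored, by $(1+\epsilon'')\alpha_j^\pm(A)$. Choose $\delta$, $\epsilon''$ and $\epsilon'$ small, in this order.
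\end{proof}

\begin{lemma}\label{lem:A2}
Let $y_1,y_2,\dots$ be exchangeable, nonnegative, integrable and independent of $\mathbf C$, and put $\bar y=\lim r^{-1}\sum_{a\le r}y_a$. Let $T_r$ have zero diagonal and off-diagonal entries $\sqrt{y_ay_b}\,\mathbf C_{ab}/r$. Then $\alpha_j^\pm(T_r)-\bar y\,\alpha_j^\pm(\mathbf C/r)\to0$ in probability as $r\to\infty$.
\end{lemma}

\begin{proof}
Write $\mathbf C/r=\sum c_jo_jo_j^T$, where the $o_j$ form a uniformly random orthonormal basis, independent of the $c_j$. The COE eigenphases have uniform density, so \eqref{eq:small} applies to the $c_j$.

Given the $c_j$, each off-diagonal entry of the part with $|c_j|\le\delta$ has second moment at most $r^{-2}\sum_{|c_j|\le\delta}c_j^2$. Its contribution to $T_r$ is therefore small in Hilbert--Schmidt norm.

The other part has a tight number of terms. Since $y_1$ is integrable, $r^{-2}\sum y_a^2\to0$. Hence $\sum_ay_ao_j(a)o_{j'}(a)\to\bar y\,\delta_{jj'}$ and $\sum_ay_a^2o_j(a)^4\to0$ in probability. The first limit identifies the eigenvalues of this part, and the second shows that its diagonal is negligible.
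\end{proof}

\end{document}
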